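\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{step}{Step}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\cL{\mathcal L}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cQ{\mathcal Q}
\newcommand\fq{\mathfrak q}
\newcommand\sD{\mathsf D}
\newcommand\sg{\mathsf g}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\tmix{{\rm T_{mix}}}
\newcommand\eps{\epsilon}

\begin{document}

\title[Mixing times and Gaussian fluctuations of square ice]{Mixing times and Gaussian fluctuations of square ice:\\ a random walk approach}
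\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study square ice, that is, uniformly distributed height functions (or proper three-colorings) of $\ZZ^2$, at an arbitrary non-frozen slope. We prove that: (i) the height variance grows logarithmically; (ii) the height field converges to a Gaussian free field; (iii) the single-site Glauber dynamics in a region of size $L$ with planar boundary height mixes in time $O(L^2\,\mathrm{polylog}(L))$, and the exponent $2$ is optimal. For dimer models such results rest on determinantal formulas, which square ice does not have. We obtain the equilibrium statements from a dynamics instead. The tower chain of Luby, Randall and Sinclair is shown to give an exact Helffer--Sj\"ostrand representation, in terms of a reversible random walk on the set of possible moves. We homogenize this walk, and we remove the contribution of long times by a two-replica argument. The mixing bound then follows from the mean curvature scheme of Caputo, Martinelli and Toninelli.
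\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A rough two-dimensional interface is expected to show two universal features. At equilibrium it should fluctuate like a Gaussian free field. Under a local reversible dynamics it should be driven by its mean curvature, so that a portion of size $L$ relaxes in a time of order $L^2$ \cite{Spo}. For real-valued heights with a uniformly convex interaction, a powerful tool is the random walk representation of covariances \cite{HS,NS,GOS}. For discrete heights, most of what is known relies on some form of exact solvability.

The best understood examples are dimer models, whose fluctuations are computed through determinants \cite{KOS}. On the dynamical side, Luby, Randall and Sinclair \cite{LRS} introduced non-local ``tower'' chains for three planar structures: lozenge tilings, domino tilings and square ice. They proved polynomial mixing for all three, and this was transferred to the single-site chains in \cite{RT}. Wilson \cite{Wilson} analyzed the lozenge tower chain sharply, using the fact that its mean height solves a linear heat equation. Caputo, Martinelli and Toninelli \cite{CMT} then obtained the bound $L^2\,\mathrm{polylog}(L)$ for the single-site lozenge dynamics with planar boundary height, and suggested that their mean curvature scheme should apply much more widely. It has since been extended to dominoes and some other dimer models \cite{LT15}. Curved limit shapes \cite{LT23} and the hexagon \cite{AT} have also been treated. All of these diffusive bounds concern determinantal models; see \cite{GG} for a discussion of how few tools there are once the exact linear structure is lost.

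The third model of \cite{LRS} is the subject of this paper. Square ice is the six-vertex model with all weights equal to one. It is not determinantal, and Wilson's linear equation is not available for it. To our knowledge, only polynomial mixing bounds far from the expected exponent were known \cite{LRS,RT,GMP}. At equilibrium and at \emph{zero slope}, the height is delocalized \cite{CPST} with logarithmic variance \cite{DHLRR,DKMO}. Convergence to the free field, again at zero slope, was proved in \cite{DKLM} for the six-vertex weights $a=b=1$, $\sqrt3\le c\le2$, a range that excludes square ice. The arguments used at zero slope depend on symmetries which a tilt destroys. For tilted non-determinantal surfaces, the free field limits known to us concern small perturbations of dimer models \cite{GMT}.

Our main contribution is to establish both universal features for square ice at \emph{every} non-frozen slope. The variance is logarithmic (Theorem \ref{th:var}), the height field converges to a Gaussian free field (Theorem \ref{th:gff}), and the mixing time with planar boundary height is $L^2$ up to logarithms (Theorem \ref{th:mix}). We use neither the Bethe ansatz nor crossing estimates.

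The usual order of the argument is reversed, since the equilibrium estimates come from a dynamics. Under the tower chain the volume below the surface has no drift in the bulk \cite{LRS}. We show that, as a result, gradients of functions evolve as a reversible random walk on the set of moves, killed at the boundary. This is an exact counterpart of the Helffer--Sj\"ostrand representation \cite{HS} for a model with discrete heights and hard constraints. Its proof is a discrete Bochner formula, in the spirit of \cite{BCDP}. Deducing a central limit theorem by homogenizing such a walk is the idea of Naddaf and Spencer \cite{NS}, and our correctors are those of \cite{KV}. Our walk is not uniformly elliptic, however, and no Brascamp--Lieb inequality is available. A geometric estimate and a two-replica argument, based on ideas of Sheffield \cite{She}, take their place.

Several questions remain open. We do not treat curved limit shapes, such as that of alternating sign matrices, nor other six-vertex weights, for which we know no chain without drift. The covariance of the limit field is given by a variational formula that we do not evaluate. We have not tried to optimize the powers of $\log L$.

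\subsection{Generalities and notation}
For a continuous time chain with invariant law $\pi$, the mixing time $\tmix$ is the first time at which the total variation distance from $\pi$ is at most $1/(2e)$ for every initial state. At time $t$ this distance is at most $e^{-\lfloor t/\tmix\rfloor}$. We use the following conventions:
\begin{enumerate}[(i)]
\item $|x|$ is the sup norm, $B(x,r)=\{y\in\ZZ^2:|y-x|\le r\}$ and $B_r=B(0,r)$;
\item ``connected'' refers to nearest neighbors, while ``$*$-connected'' also allows diagonal steps;
\item $\partial A$ is the set of sites outside $A$ that have a neighbor in $A$. It is $*$-connected if $A$ is finite and both $A$ and $A^c$ are connected;
\item $c,C$ are positive constants that may change from line to line.
\end{enumerate}

\section{Square ice with ``planar'' boundary conditions}

A \emph{height function} is a map $h:\ZZ^2\to\ZZ$ such that $h(x)\equiv x_1+x_2 \pmod 2$ and $|h(x)-h(y)|=1$ for neighbors $x,y$. Its values modulo $3$ form a proper coloring. Height functions are closed under pointwise maximum $\vee$ and minimum $\wedge$. For a finite set $\Lambda$ and a height function $\xi$, let $\pi^\xi_\Lambda$ be the uniform law on the set $\Omega^\xi_\Lambda$ of height functions equal to $\xi$ outside $\Lambda$.

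\subsection{Heat bath dynamics and monotonicity}
In the Glauber dynamics, each site of $\Lambda$ is updated at rate one and receives a uniform height among those compatible with its neighbors. The invariant law is $\pi^\xi_\Lambda$. All initial and boundary conditions can be coupled so that the pointwise order is preserved. In particular $\pi^\xi_\Lambda$ is stochastically increasing in $\xi$. We refer to these facts as \emph{monotonicity}.

\subsection{Gibbs measures}
We use the following result of Sheffield \cite[Chapters 6 and 9]{She}. For each $u\in(-1,1)^2$ there is a unique ergodic law $\pi_u$ on the gradients of height functions which has mean gradient $u$ and is conditionally uniform in every finite box. Moreover, $\pi_u$ is tail trivial. We write $\PP,\EE$ for $\pi_u$ and its expectation. Throughout, $\cK$ is a compact subset of $(-1,1)^2$, and the constants in Sections \ref{sec:var} and \ref{sec:mix} are uniform over slopes in $\cK$.

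The next lemma collects two standard facts \cite{CEP,She}.

\begin{lemma}\label{lem:basic}
Under $\pi_u$ the law of $h(x)-h(0)$ is log-concave on its parity class, and
\begin{equation}\label{azuma}
\PP\big(|h(x)-h(0)-u\cdot x|\ge t\big)\le 2e^{-ct^2/|x|}.
\end{equation}
\end{lemma}
\begin{proof}
Condition on the gradients outside a large box, so that the exterior can only be shifted rigidly. Let $Z(a,b)$ count the remaining height functions with $h(0)=a$ and $h(x)=b$. It depends only on $b-a$, and it is log-supermodular by the four functions theorem \cite{AD}. Hence it is log-concave in $b-a$. Next fix $h(0)$ and reveal the heights along a shortest path to $x$. By monotonicity each step changes the conditional mean of $h(x)$ by at most $2$, so Azuma's inequality applies. Let the box grow and use tail triviality.
\end{proof}

\subsection{Main results}

\begin{theo}\label{th:var}
For $u\in\cK$ and $|x|\ge C$,
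\begin{equation}\label{logvar}
c\log|x|\le \Var_{\pi_u}\big(h(x)-h(0)\big)\le C\log|x| .
\end{equation}
Moreover, let $\Lambda\subset B_L$, let $\ell$ be an affine function with slope in $\cK$, and suppose that $\xi\le\ell$ on $\partial\Lambda$. Then for $L$ large
\begin{equation}\label{flat}
\pi^\xi_\Lambda\big(\exists x\in\Lambda:\ h(x)>\ell(x)+(\log L)^2\big)\le e^{-c(\log L)^{3/2}} .
\end{equation}
The symmetric bound holds if $\xi\ge\ell$ on $\partial\Lambda$.
\end{theo}

For $\phi\in C_c^\infty(\RR^2)$ set
\[
h_L(\phi)=\sum_{x\in\ZZ^2}\big(h(x)-u\cdot x\big)\int_{(x+[0,1)^2)/L}\phi .
\]
If $\int\phi=0$, this is a centered function of the gradients.

\begin{theo}\label{th:gff}
For every $u\in(-1,1)^2$ there is a positive definite matrix $\mathsf A=\mathsf A(u)$ such that the following holds. For every $\phi\in C_c^\infty(\RR^2)$ with $\int\phi=0$, the law of $h_L(\phi)$ under $\pi_u$ converges as $L\to\infty$ to the centered Gaussian law of variance
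\[
\int\phi\,(-\nabla\cdot\mathsf A\nabla)^{-1}\phi=\frac1{(2\pi)^2}\int_{\RR^2}\frac{|\hat\phi(p)|^2}{p\cdot \mathsf Ap}\,dp .
\]
The variances converge as well.
\end{theo}

By linearity, the convergence holds jointly for any finite family of test functions.

\begin{theo}\label{th:mix}
Let $u\in\cK$ and $\Lambda\subset B_L$, and suppose that $|\xi(x)-u\cdot x|\le(\log L)^2$ on $\partial\Lambda$. For $L$ large, the Glauber dynamics on $\Omega^\xi_\Lambda$ satisfies
\[
\tmix\le L^2(\log L)^C .
\]
If $\Lambda=B_L$, then also $\tmix\ge L^2(\log L)^{-C}$.
\end{theo}

\subsection{Tower dynamics with ``floor'' and ``ceiling''}\label{sec:tower}
Let $h^-\le h^+$ be height functions that agree outside $\Lambda$, and let $\Omega=\{h:h^-\le h\le h^+\}$. This includes the case $\Omega=\Omega^\xi_\Lambda$.

A \emph{run} of $h$ is a horizontal or vertical segment of sites along which $h$ is monotone. A \emph{move} is a pair $\tau=(h,S)$, where $S$ is a finite run such that $h^S:=h+2\cdot1_S$ is a height function. It goes from $h$ to $h^S$, and it is \emph{allowed} if both belong to $\Omega$. Its length is $|\tau|=|S|$. Its \emph{root} $x(\tau)$ is the lowest site of $S$, which is a local minimum of $h$.

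The subsets of $S$ that can be raised are exactly its initial portions, counted from the root. Since height functions are closed under $\vee$ and $\wedge$, two moves $S,S'$ from $h$ are therefore disjoint, or nested, or share only their root. In each case $S'\setminus S$ is empty or a move from $h^S$.

Let $d(x)$ be the number of neighbors of $x$ that are lower than $x$. Suppose that $d(x)=1$, with lower neighbor $x+e$. The constraints force the two neighbors of $x+e$ off the line $x+\ZZ e$ to be higher than $x+e$. Continuing in the direction $e$ until a local minimum is reached, we obtain a run $S_x$, called the \emph{tower} of $x$. If $d(x)=0$ we set $S_x=\{x\}$. We call $x$ \emph{rising} if $d(x)\le1$. The moves from $h$ are exactly the finite towers of the rising sites. Symmetrically, $x$ is \emph{falling} if $d(x)\ge3$, and the finite towers of the falling sites are the moves that end at $h$. Rising and falling sites are called \emph{active}. Every site of a tower is active.

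The \emph{tower chain} \cite{LRS} performs each allowed move $\tau$, in either direction, at rate $c_\tau=c_{|\tau|}$, where
\[
c_1=2,\qquad c_n=1/n\quad(n\ge2).
\]
We also write $c_S=c_{|S|}$. The chain is irreducible and reversible for the uniform law on $\Omega$. Let $\cL$ be its generator, and let $V(h)=\frac12\sum_{x\in\Lambda}h(x)$. The next lemma is essentially the computation of \cite{LRS}.

\begin{lemma}\label{lem:drift}
Let $b^+$ (resp.\ $b^-$) be the sum of $|2-d(x)|$ over the rising (resp.\ falling) sites of $\Lambda$ whose tower is not an allowed move. Then, with $\Delta$ the lattice Laplacian,
\[
\cL V=\tfrac12\sum_{x\in\Lambda}\Delta h(x)-b^++b^- ,
\]
and each of the three terms, taken with its sign, is non-increasing in $h$.
\end{lemma}
\begin{proof}
An allowed tower $S_x$ contributes $\pm c_{S_x}|S_x|=2-d(x)=\frac12\Delta h(x)$ to $\cL V$. This gives the formula. Now raise a single site $z$ by an allowed move. The first term decreases by the number of neighbors of $z$ outside $\Lambda$. A rising site counted in $b^+$ differs from $z$, and its new tower is $S_x\setminus\{z\}$. This tower still contains a site where $h=h^+$, and $d(x)$ has not increased. So $b^+$ does not decrease. The argument for $b^-$ is symmetric.
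\end{proof}

\section{Strategy of the proof}

\begin{step}
Covariances under $\pi^\xi_\Lambda$ are given by the Green function of a reversible random walk on moves, killed near $\partial\Lambda$.
\end{step}
This is Proposition \ref{prop:rw}. The jump rates are non-negative because $c_n$ is decreasing, and there is no killing in the bulk because of Lemma \ref{lem:drift}.

\begin{step}
The Dirichlet form of the walk dominates that of the simple random walk on $\ZZ^2$, up to random weights with finite moments of all orders.
\end{step}
The walk moves along active sites, and it can go around the clusters of inactive sites at a polynomial cost (Proposition \ref{prop:comp}). These clusters are small under $\pi_u$ (Proposition \ref{prop:facet}).

Since the planar walk is recurrent, this bounds a variance only if the boundary is nearby. The next step provides such a boundary in infinite volume.

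\begin{step}
The difference of two samples produces a random domain whose boundary passes through a prescribed box, and which carries the variance up to an additive constant.
\end{step}
This gives Theorem \ref{th:var}. For Theorem \ref{th:gff} we split $h_L(\phi)$ into a part which relaxes within time $O(L^2)$ and a slower remainder.

\begin{step}
The first part is Gaussian in the limit, and the remainder is negligible.
\end{step}
The first assertion is homogenization (Proposition \ref{prop:hom}). It implies that the height is spread out, which allows us to make the additive constant of Step 3 small (Proposition \ref{prop:slow}). Finally, Theorem \ref{th:mix} follows from \eqref{flat} and from a mixing bound between a floor and a ceiling.

\section{Height fluctuations: Proof of Theorem \ref{th:var}}\label{sec:var}

We first state three key results. Let $\Omega=\Omega^\xi_\Lambda$ and $\pi=\pi^\xi_\Lambda$. For a function $f$ on $\Omega$ and functions $U,W$ on allowed moves, put
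\[
Df(h,S)=\frac{f(h^S)-f(h)}{|S|},\qquad \langle U,W\rangle=\frac1{|\Omega|}\sum_\tau c_\tau|\tau|^2U(\tau)W(\tau).
\]
Then $\langle Df,Dg\rangle=-\pi[g\cL f]$.

\begin{prop}\label{prop:rw}
There are symmetric weights $k(\tau,\tau')\ge0$ and weights $\kappa(\tau)\ge0$ such that the quadratic form
\[
\cQ(U)=\frac1{|\Omega|}\Big[\frac12\sum_{\tau,\tau'}k(\tau,\tau')\big(U(\tau')-U(\tau)\big)^2+\sum_\tau\kappa(\tau)U(\tau)^2\Big]
\]
satisfies, for all $f$ and $W$,
\begin{equation}\label{inter}
\cQ(Df,W)=\langle D(-\cL f),W\rangle .
\end{equation}
The weights have the following properties.
\begin{enumerate}[(a)]
\item If $S,S'$ are disjoint moves from $h$, then $k((h,S),(h^{S'},S))\ge1/|S'|$. If $\tau$ is split into two consecutive moves and $\tau'$ is one of them, then $k(\tau,\tau')\ge1/|\tau|$.
\item $\kappa(\tau)\ge1$ if $\tau$ changes $b^+$ or $b^-$, or if its segment has a neighbor outside $\Lambda$. Otherwise $\kappa(\tau)=0$. Always $\kappa(\tau)\le C|\tau|$.
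\item $k(\tau,\tau')\le C|\tau||\tau'|$, and this weight does not depend on $\Lambda$ if neither segment has a neighbor outside $\Lambda$. If it is positive and the roots differ, then the two segments are within distance $2$, and the starting configurations differ by at most two moves touching them.
\end{enumerate}
\end{prop}

Let $U_f=Dv$, where $-\cL v=f-\pi[f]$. Then \eqref{inter} gives $\cQ(U_f,W)=\langle Df,W\rangle$, and hence
\begin{equation}\label{HS}
\Cov_\pi(f,g)=\langle Dg,U_f\rangle,\qquad
\Var_\pi(f)=\cQ(U_f)=\max_W\big[2\langle Df,W\rangle-\cQ(W)\big].
\end{equation}

A \emph{facet} of $h$ is a connected component of the set of inactive sites. Let $R_x$ be the smallest power of two $r\ge100$ such that all facets and runs meeting $B(x,r)$ have diameter at most $r/100$.

\begin{prop}\label{prop:facet}
For $u\in\cK$ one has $\PP(R_0>r)\le Ce^{-r^c}$.
\end{prop}

\begin{prop}\label{prop:comp}
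For each $U$ there are functions $\hat U(h,x)$ and $\sg(h,x)$ on $\Omega\times\ZZ^2$ such that $\pi[\sum_x\sg(h,x)^2]\le C\cQ(U)$ and such that, when $R_x<\infty$, the following quantities are at most $R_x^C\,\sg(h,x)$:
\begin{enumerate}[(i)]
\item $|\hat U(h,x)-\hat U(h,y)|$, for every neighbor $y$ of $x$;
\item $|\hat U(h,x)-U(h,S)|$, for every allowed move $(h,S)$ with $x\in S$;
\item $|\hat U(h,x)|$, if $x$ lies in the infinite component of $\Lambda^c$.
\end{enumerate}
\end{prop}

A function $\eta$ on $\ZZ^2$ will also be regarded as the function $\eta(x(\tau))$ on moves. For $b\ge2a$, let $\eta_{a,b}$ equal $1$ on $B_a$, vanish outside $B_b$, and be affine in $\log|x|$ in between. Let $\cQ^\circ$ be $\cQ$ without the terms in $\kappa$. By (c), the moves from $h$ rooted at $x$ are joined to moves with another root by a total weight of at most $R_x^C$, and those roots lie in $B(x,R_x)$. So if $h$ has law $\pi_u$, Proposition \ref{prop:facet} gives, in any domain,
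\begin{equation}\label{cap}
\EE\,\cQ^\circ(\eta_{a,b})\le C/\log(b/a).
\end{equation}

\subsection{Random domains}\label{sec:rep}
Suppose that $h$ has law $\pi_u$, that $\cF$ is a $\sigma$-field, and that $A$ is a bounded random set. We call $A$ a \emph{Markov domain} if $A$ and $h|_{A^c}$ are $\cF$-measurable and $h$ is conditionally uniform in $A$ given $\cF$. The results above then apply conditionally on $\cF$.

\begin{lemma}\label{lem:poinc}
Let $A$ be a Markov domain such that $A^c$ is connected and meets $B_L$. Let $U$ be an $\cF$-measurable function on the moves allowed in $A$, and let $q=\EE\cQ(U)$. For fixed $m$ put
\[
w(x)=\Big\|R_x^m\max_{S\ni x}|U(h,S)|\Big\|_{3/2},
\]
the maximum being over allowed moves from $h$. Then $w(x)^2\le Cq\log L$ for $x\in B_L$, and $\sum_{x\in B_L}w(x)^2\le CqL^2$. Consequently, if $f=\sum_{x\in B_L}\alpha_xh(x)$,
\begin{equation}\label{condvar}
\EE\Var(f\mid\cF)\le C\min\big\{\|\alpha\|_1^2\log L,\ L^4\|\alpha\|_\infty^2\big\}.
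\end{equation}
\end{lemma}
\begin{proof}
Choose $z$ uniformly in $B_{3L}\setminus B_{2L}$. Go from $x$ to $z$ along a lattice approximation of the straight segment, and then around the square $\{y:|y|=|z|\}$. This route meets $A^c$, and it visits a given $y$ with probability at most $C/(1+|x-y|)$. Sum the bounds of Proposition \ref{prop:comp} along the route and average over $z$. H\"older's inequality and Proposition \ref{prop:facet} give
\[
w(x)\le C\sum_{y\in B_{3L}}\frac{\|\sg(h,y)\|_2}{1+|x-y|},\qquad\text{where}\quad \sum_y\|\sg(h,y)\|_2^2\le Cq .
\]
The two bounds on $w$ follow from the Cauchy--Schwarz and Young inequalities. For \eqref{condvar} take $U=U_f$. By \eqref{HS}, $\EE\Var(f\mid\cF)=q=\EE\langle Df,U_f\rangle\le C\sum_x|\alpha_x|w(x)$, with $m=2$.
\end{proof}

We now construct such a domain. Fix $N>L$. Sample $h$ from $\pi_u$, fixing its value at a site outside $B_N$, and obtain $h'$ by resampling $h$ in $B_N$. By tail triviality, local functions of the gradients of $h$ and of $h'$ become independent as $N\to\infty$. The integer-valued function $Z=(h-h')/2$ changes by at most $1$ along an edge.

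We define a tree of connected sets $E$, each with connected complement, such that $Z$ takes a constant value $j(E)$ on $\partial E$. The root is $B_N$, with $j=0$. Given $E$, let $E_0$ be the set of sites of $E$ joined to $\partial E$ by a path on which $|Z-j(E)|\le1$. The children of $E$ are the components of $E\setminus(E_0\cup\partial E_0)$. On the boundary of a child, $Z=j(E)\pm2$. The sign is constant, because this boundary is $*$-connected and $Z$ changes by at most $2$ along a diagonal.

Let $E_L$ be the smallest set of the tree containing $B_L$, let $j_L=j(E_L)$, and let $A_L$ be the union of the children of $E_L$. Let $\cF_L$ be generated by $A_L$ and by $h,h'$ outside $A_L$. The construction of $A_L$ reveals no height inside it. So, given $\cF_L$, the two samples are independent and uniform in $A_L$. The set $A_L^c$ is connected, and it meets $B_L$ because no child contains $B_L$. Thus Lemma \ref{lem:poinc} applies to both samples.

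In a child $E$, the boundary conditions of $h$ and $h'$ differ by a constant. Hence
\begin{equation}\label{mean}
\EE[Z(x)\mid\cF_L]=j(E)\ \text{ on each child }E\text{ of }E_L,\qquad
\big|\EE[Z(x)\mid\cF_L]-j_L\big|\le2\ \text{ on }E_L .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:var}]
Let $f=h(x)-h(0)$ and $L=|x|$. By \eqref{condvar} and \eqref{mean},
\[
\EE\big(f(h)-f(h')\big)^2\le2\,\EE\Var(f\mid\cF_L)+64\le C\log L .
\]
The left side tends to $2\Var(f)$ as $N\to\infty$, which proves the upper bound.

For the lower bound, use multiples of $W=\eta_{1,L/2}$ in \eqref{HS}, in the box $B_N$ with $N\to\infty$. By \eqref{azuma}, a descending path from the origin ends within a bounded distance with positive probability. So local minima have positive density, and $|\EE\langle Df,W\rangle|\ge c$ for $L$ large. By \eqref{cap}, $\Var(f)\ge c\log L$.

By \eqref{logvar} and log-concavity, for $x,y\in B_{L+1}$,
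\[
\PP\big(|h(x)-h(y)-u\cdot(x-y)|\ge t\big)\le Ce^{-ct/\sqrt{\log L}} .
\]
Let $u$ be the slope of $\ell$. Fix the height at one site of $\partial B_L$ within distance one of $\ell+\frac12(\log L)^2$. Then $\ell\le h\le\ell+(\log L)^2$ on $B_{L+1}$, except with probability $e^{-c(\log L)^{3/2}}$. When $h\ge\ell$ on $\partial\Lambda$, its conditional law in $\Lambda$ dominates $\pi^\xi_\Lambda$. This proves \eqref{flat}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rw}}
For a function $\omega$ on allowed moves, let
\[
\operatorname{div}\omega(h)=\sum_{\tau\text{ from }h}c_\tau\omega(\tau)-\sum_{\tau\text{ to }h}c_\tau\omega(\tau).
\]
With $df(\tau)=|\tau|Df(\tau)$ we have $\operatorname{div}df=\cL f$. A \emph{cell} consists of two sequences of allowed moves, its sides, with the same initial and the same final configuration. The curl of $\omega$ on a cell is its sum along one side minus its sum along the other. Write $(S,S')$ for ``raise $S$, then raise $S'$''. We use four kinds of cells, each with weight $c_Sc_{S'}$:
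\begin{itemize}
\item \emph{squares}: $(S,S')$ and $(S',S)$, where $S,S'$ are disjoint moves from one configuration;
\item \emph{triangles}: $(S,S')$ and the single move $S\cup S'$;
\item \emph{forks}: $(S,S'\setminus\{z\})$ and $(S',S\setminus\{z\})$, where $S,S'$ start at the same configuration, have length at least $2$, and share only their root $z$;
\item \emph{reversed forks}: $(S\setminus\{z\},S')$ and $(S'\setminus\{z\},S)$, where $S,S'$ end at the same configuration, have length at least $2$, and share only their top site $z$.
\end{itemize}
Let $M$ be the symmetric matrix of the quadratic form
\[
\sum_h(\operatorname{div}\omega(h))^2+\sum_{\text{cells}}c_Sc_{S'}(\operatorname{curl}\omega)^2 .
\]
We claim that its off-diagonal entries are non-positive. The first sum gives $c_\tau c_{\tau'}$ to two moves with a common start or a common end, and $-c_\tau c_{\tau'}$ to two consecutive moves. A cell gives minus its weight to two moves on opposite sides, and plus its weight to two consecutive moves on one side.

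Two moves with a common start lie on opposite sides of a square, a triangle or a fork, according as they are disjoint, nested or share only their root. Since $c_n$ is decreasing, the weight of this cell is at least $c_\tau c_{\tau'}$. Moves with a common end are treated symmetrically.

Now consider consecutive moves $(S,T)$. Any cell having them as a side has weight at most $c_Sc_T$, again because $c_n$ is decreasing. It suffices to check that there is at most one such cell. There is at most one of each kind. A square requires that $T$ can be raised before $S$, which fails for the other kinds. A triangle requires $T$ to be attached to the top site of $S$, while a fork requires it to be attached to the root $z$ of $S$, with $|S|\ge2$. These cases exclude each other, and so do triangles and reversed forks. Finally, suppose there is both a fork and a reversed fork, and let $z'$ be the top site of $T$. Then $T\cup\{z\}$ and $S\cup\{z'\}$ are both the segment from $z$ to $z'$. This is impossible, since $S\cap T=\emptyset$ and $|S|\ge2$. The claim follows.

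Define $\cQ(U)=|\Omega|^{-1}\,\omega\cdot M\omega$, where $\omega(\tau)=|\tau|U(\tau)$. Since $\operatorname{curl}df=0$, summation by parts gives $(M\,df)(\tau)=-c_\tau\,d(\cL f)(\tau)$, which is \eqref{inter}. Since $dV(\tau)=|\tau|$, the form $\cQ$ has the stated shape, with
\[
k(\tau,\tau')=-|\tau||\tau'|M(\tau,\tau'),\qquad \kappa(\tau)=|\tau|(M\,dV)(\tau)=-c_\tau|\tau|\,d(\cL V)(\tau).
\]
Lemma \ref{lem:drift} gives $\kappa\ge0$ and (b). For the upper bound in (b), note that a move changes the contribution of $x$ to $b^\pm$ only if it changes $d(x)$.

The square gives $k((h,S),(h^{S'},S))\ge|S|^2c_Sc_{S'}\ge1/|S'|$. If a move of length $a+b$ is split into parts of lengths $a$ and $b$, the triangle joins it to the former with weight at least $a(a+b)c_a(c_b-c_{a+b})\ge a/b$. This proves (a).

Property (c) is read off from the list of cells. A pair of moves lies in boundedly many cells. Two moves with a common endpoint whose segments do not touch lie in a square, and their entry in $M$ vanishes.\qed

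\subsection{Proof of Proposition \ref{prop:facet}}\label{sec:facet}
We first describe the facets. An inactive site is either a \emph{saddle}, with two opposite lower neighbors, or a site around which $h$ is affine with gradient in $\{\pm1\}^2$. The neighbors of a saddle are active, and adjacent sites of the second kind have the same gradient. So a facet is a single saddle, or a set on which $h$ is affine with gradient in $\{\pm1\}^2$.

A finite facet has connected complement. Indeed, the row and the column through an enclosed site meet the facet on both sides. The Lipschitz constraint then forces $h$ to equal the same affine function in between, so every enclosed site is inactive and belongs to the facet.

Let $n=\lfloor r^{1/5}\rfloor$ and fix a small $\eps=\eps(\cK)$. By \eqref{azuma}, except with probability $Cr^4e^{-cn}$,
\begin{equation}\label{good}
|h(x)-h(y)-u\cdot(x-y)|\le\eps\max\{|x-y|,n\}\qquad\text{for all }x,y\in B_{3r}.
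\end{equation}
On this event, runs meeting $B_r$ have diameter at most $n$.

By symmetry, it remains to treat facets of gradient $(1,1)$. The function $G=(x_1+x_2-h)/2$ has increments in $\{0,1\}$. In the coordinates $t=x_1-x_2$, $s=x_1+x_2$, the boundary of $\{G\le i\}$ is a path $s=\gamma_i(t)$ with steps $\pm1$. The only constraints are that $\gamma_i\le\gamma_{i+1}$ and that two paths share no edge. A facet lies between two consecutive paths, and $\gamma_{i+1}-\gamma_i\ge4$ throughout the interior of its range of times.

Let $m=n^2$. On the event \eqref{good} and inside $B_{2r}$, consecutive paths are within distance $Cn$, and their slopes over time intervals of length $m$ are bounded away from $\pm1$. A facet of diameter larger than $r/100$ meeting $B_r$ therefore covers $cr/m$ consecutive intervals $[am,(a+1)m]$.

Fix $i$. Condition on all other paths, on $\gamma_i,\gamma_{i+1}$ outside these intervals, and on their values at multiples of $m$, which we assume satisfy the two properties just stated. The intervals are then independent. We claim that on each of them
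\begin{equation}\label{touch}
\PP\big(\gamma_{i+1}-\gamma_i\ge4\text{ throughout the interval}\mid\cdots\big)\le1-c/m .
\end{equation}

To see this, take independent paths $\gamma,\gamma'$ with the prescribed endpoints. Let $\gamma$ be uniform among the paths compatible with $\gamma_{i-1}$, and $\gamma'$ among those compatible with $\gamma_{i+2}$. Put $F(j)=\PP(\min(\gamma'-\gamma)\ge2j)$. All pairs with $\gamma'-\gamma\ge2$ are admissible, so the left side of \eqref{touch} is at most $F(2)/F(1)$. (If $F(1)=0$ there is nothing to prove.)

The function $F$ is log-concave, by the argument of Lemma \ref{lem:basic}. Indeed, if the constraints on $\gamma$ and $\gamma'$ are shifted by $2a$ and $2b$, the number of pairs with $\gamma\le\gamma'$ is proportional to $F(a-b)$ and is log-supermodular in $(a,b)$.

By the FKG inequality, $\gamma$ dominates the free bridge with its endpoints, and $\gamma'$ is dominated by the corresponding one. At the middle time these bridges have variance at least $cm$, and their means differ by at most $C\sqrt m$. The central limit theorem gives $F(1)\le1-c$. Since $F(-m)=1$, log-concavity yields $F(2)/F(1)\le(1-c)^{1/(m+1)}$, which proves \eqref{touch}.

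A union bound over $i$ and over the first interval shows that a large facet occurs with probability at most $Cr^4(e^{-cn}+e^{-cr/m^2})$.\qed

\subsection{Proof of Proposition \ref{prop:comp}}\label{sec:comp}
For an active site $y$ of $h$, let $U[h,y]$ be the value of $U$ on the move given by the tower $S_y$, or zero if that move is not allowed. Call \emph{elementary} a difference $U(\tau)-U(\tau')$ as in Proposition \ref{prop:rw}(a), or a value $U(\tau)$ with $\kappa(\tau)\ge1$. We write differences of $U[h,\cdot]$ as signed sums of elementary terms.

\smallskip\noindent\emph{Neighbors.} Let $y,z$ be active neighbors with $h(z)=h(y)+1$. We show that boundedly many terms suffice.

If $z$ is rising, then so is $y$, and $S_z=S_y\cup\{z\}$. If $S_z$ is allowed, the difference is elementary. If only $S_y$ is allowed, then $z\notin\Lambda$, and $U[h,y]$ is elementary. If neither is allowed, both values vanish. The case where $y$ is falling is symmetric.

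It remains to consider $y$ rising and $z$ falling. Suppose that only $S_z$ is allowed. Either $y\notin\Lambda$, or lowering $S_z$ increases $d(y)$ and so changes $b^+$. In both cases $U[h,z]$ is elementary. The case where only $S_y$ is allowed is symmetric.

Suppose finally that both are allowed. The set $S_y\setminus\{y\}$ is not adjacent to $S_z$, and $S_z\setminus\{z\}$ is not adjacent to $S_y$, because the heights differ by at least $2$. So we may raise the first set and lower the second. In the resulting configuration $y$ is a local minimum and $z$ is a local maximum. By (a), the moves $S_y$ and $S_z$ are joined by elementary terms to the flips of $y$ and of $z$ at this configuration. These two flips are the two parts of a single move on $\{z,y\}$, and (a) applies again.

\smallskip\noindent\emph{Diagonal neighbors.} Let $y,z$ be active and diagonally adjacent. If they have an active common neighbor, or if their towers meet or are adjacent, we use the previous case repeatedly. If neither tower is allowed, both values vanish.

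Otherwise suppose that $S_y$ is allowed, and perform it to obtain $h'$. A common neighbor $v$ of $y$ and $z$ is adjacent to exactly one site of $S_y$, so it is active in $h'$. The tower of $y$ in $h'$ is $\{y\}$, and that of $z$ is still $S_z$. Thus $U[h,y]-U[h',y]$ and $U[h,z]-U[h',z]$ are elementary or zero. We apply the previous case to $y,v,z$ in $h'$.

\smallskip\noindent\emph{Conclusion.} Let $\hat U(h,x)=U[h,y]$, where $y$ is an active site nearest to $x$, and let $r=R_x$. By Section \ref{sec:facet}, the boundary of a finite facet is a $*$-connected set of active sites. A lattice path between active sites can therefore be turned into a $*$-path of active sites, by going around the facets it meets. In case (iii), a path in $\Lambda^c$ from $x$ reaches an active site $y\notin\Lambda$ as soon as it leaves the facet of $x$, and $U[h,y]=0$.

So each quantity in (i)--(iii) is a sum of at most $Cr^3$ elementary terms. These involve only moves inside $B(x,r)$, at configurations obtained from $h$ by at most five upward or downward moves inside $B(x,r)$. Their weights are at least $c/r$.

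Let $\Gamma_r(h,x)$ be the sum of the terms of $|\Omega|\cQ(U)$ that involve such a move. Each term is counted by at most $r^{C_0}$ pairs $(h,x)$, for an absolute constant $C_0$. The proposition follows with $\sg(h,x)^2=\sum_r r^{-C_0-1}\Gamma_r(h,x)$, the sum being over powers of two.\qed

\section{Gaussian free field: Proof of Theorem \ref{th:gff}}

Fix $u$, and fix $\phi$ with $\int\phi=0$. Write $X=h_L(\phi)$. Let $\cL_N$ be the tower generator in $B_N$ with frozen exterior, acting on $L^2(\pi_u)$, and let $\cE_N(g)=-\EE[g\cL_Ng]$. In this section $\langle\cdot,\cdot\rangle$ and $\cQ$ include the expectation over the boundary condition and the domain, and $\|U\|^2=\langle U,U\rangle$. For $s>0$ put
\[
\lambda=s/L^2,\qquad Y=\lambda(\lambda-\cL_N)^{-1}X .
\]
Thus $Y$ is the part of $X$ which survives for a time $L^2/s$. We always let $N\to\infty$ first and then $L\to\infty$, and $o(1)$ refers to this double limit.

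\begin{prop}\label{prop:hom}
There are $\mu>0$ and a non-negative definite matrix $\sD$, depending only on $u$, such that with
\[
\sigma_s^2=4\mu^2\int\phi\,(s\mu-\nabla\cdot\sD\nabla)^{-1}\phi
\]
one has, uniformly over functions $\Phi$ with $|\Phi'|,|\Phi''|\le1$,
\begin{equation}\label{stein}
\EE\big[(X-Y)\Phi(X)\big]=\sigma_s^2\,\EE\Phi'(X)+o(1).
\end{equation}
\end{prop}

\begin{prop}\label{prop:slow}
For each $\eps>0$ there is $C_\eps$ such that, for $L\ge L_0(\eps)$, $N\ge N_0(L,\eps)$ and all $g\in L^2(\pi_u)$,
\[
|\EE[Xg]|\le C_\eps L\,\cE_N(g)^{1/2}+\eps\|g\|_2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:gff}]
By the definition of $Y$, $\EE[XY]=\|Y\|_2^2+\lambda^{-1}\cE_N(Y)$. Proposition \ref{prop:slow} with $g=Y$ gives
\begin{equation}\label{Ysmall}
\|Y\|_2^2\le\EE[XY]\le(C_\eps\sqrt s+\eps)^2 .
\end{equation}
By \eqref{stein} with $\Phi(x)=x$, we have $\EE X^2=\sigma_s^2+\EE[XY]+o(1)$. So $\EE X^2$ is bounded in $L$, and $\sigma_s^2$ stays bounded as $s\downarrow0$. Since this holds for every $\phi$, the matrix $\sD$ is non-degenerate.

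Set $\mathsf A=\sD/(4\mu^2)$, so that $\sigma^2=\lim_{s\downarrow0}\sigma_s^2$ is the variance in the theorem. Letting $s\downarrow0$ and then $\eps\downarrow0$ in \eqref{stein} and \eqref{Ysmall}, we obtain
\[
\EE X^2\to\sigma^2,\qquad \EE[X\Phi(X)]-\sigma^2\EE\Phi'(X)\to0 .
\]
Taking for $\Phi$ multiples of sines and cosines, we see that the characteristic function of any limit law solves $\chi'(t)=-\sigma^2t\chi(t)$. Hence that law is Gaussian with variance $\sigma^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hom}}
By Proposition \ref{prop:rw}(c), the weights $k$ are well defined in infinite volume. A function of a move, or of a pair of moves, is \emph{stationary} if it is invariant under translations of the lattice and of the heights. For stationary $\Xi$ put
\[
\fq(\Xi)=\frac12\,\EE\sum_{\tau}\sum_{\tau'}k(\tau,\tau')\,\Xi(\tau,\tau')^2,\qquad \mu=\EE\sum_{\tau}c_\tau|\tau|^2 ,
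\]
where $\tau$ ranges over the moves from $h$ rooted at the origin. Write $\delta(\tau,\tau')=x(\tau')-x(\tau)$ and $\mathsf d\chi(\tau,\tau')=\chi(\tau')-\chi(\tau)$. Proposition \ref{prop:facet} gives $0<\mu<\infty$ and $\fq(|\delta|^2)<\infty$.

Let $\theta_i$ be the $\fq$-orthogonal projection of the coordinate $\delta_i$ onto the orthogonal complement of
\[
\{\mathsf d\chi:\ \chi\text{ bounded and stationary},\ \fq(\mathsf d\chi)<\infty\},
\]
and set $\sD_{ij}=\fq(\theta_i,\theta_j)=\fq(\delta_i,\theta_j)$.

If $\chi$ is stationary and $\fq(\mathsf d\chi)=0$, then $\chi$ is constant. Indeed, by Section \ref{sec:comp} it takes the same value on all moves from $h$, and this value is constant by ergodicity.

Let $U=D(\lambda-\cL_N)^{-1}X$, so that
\begin{equation}\label{XY}
\EE[(X-Y)g]=\langle Dg,U\rangle\qquad\text{for all }g .
\end{equation}
By \eqref{inter}, $U$ maximizes
\[
J_N(W)=2\langle DX,W\rangle-\lambda\|W\|^2-\cQ(W).
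\]
Since $k,\kappa\ge0$, the maximum principle gives $|U|\le\|DX\|_\infty/\lambda\le C/s$. Let
\[
\psi_*=2\mu(s\mu-\nabla\cdot\sD\nabla)^{-1}\phi .
\]
This is a Schwartz function, and $\sigma_s^2=2\mu\int\phi\psi_*=\int(s\mu\psi_*^2+\nabla\psi_*\cdot\sD\nabla\psi_*)$. We show that $\max J_N\to\sigma_s^2$.

\smallskip\noindent\emph{Lower bound.} For $\psi\in C_c^\infty$ and $\chi_1,\chi_2$ as above, take
\begin{equation}\label{test}
W(\tau)=\psi(x(\tau)/L)-L^{-1}\sum_i\partial_i\psi(x(\tau)/L)\,\chi_i(\tau).
\end{equation}
Then $\mathsf dW=L^{-1}\sum_i\partial_i\psi\,(\delta_i-\mathsf d\chi_i)+O(L^{-2}|\delta|^2)$. The boundary of $B_N$ alters the weights of the terms of $\cQ(W)$ only if there is a run of length $cN$ in $B_N$, and this is negligible as $N\to\infty$. Choose $\psi$ close to $\psi_*$ and $\delta_i-\mathsf d\chi_i$ close to $\theta_i$. Then $J_N(W)\ge\sigma_s^2-\eps+o(1)$, with $\eps$ arbitrarily small.

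\smallskip\noindent\emph{Upper bound.} For fixed $L$, let $U^L$ be a weak-$*$ limit of $U$, along a sequence of values of $N$ that realizes $\limsup_N J_N(U)$. By lower semicontinuity, $\limsup_NJ_N(U)\le J(U^L)$, where $J$ is the functional in infinite volume. In particular $J(U^L)\ge0$, so $\cQ(U^L)$ is bounded in $L$.

For $\psi\in C_c^\infty$ and $\tau$ rooted at the origin, define the stationary functions
\begin{align*}
U^\psi(\tau)&=L^{-2}\sum_x\psi(x/L)\,U^L(\tau+x),\\
\Xi^\psi(\tau,\tau')&=L^{-1}\sum_x\psi(x/L)\,\mathsf dU^L(\tau+x,\tau'+x),
\end{align*}
where $\tau+x$ denotes the translate of the move and of its configuration. By the Cauchy--Schwarz inequality, $\fq(\Xi^\psi)\le C\cQ(U^L)\le C$. Summation by parts gives
\begin{equation}\label{sbp}
\Xi^\psi=L\,\mathsf dU^\psi-\sum_i\delta_i\,U^{\partial_i\psi}(\tau')+O(|\delta|^2/L).
\end{equation}
Hence $\fq(\mathsf dU^\psi)\le C/L^2$, and every weak-$*$ limit of $U^\psi$ is constant. Along a subsequence there is thus a bounded function $\bar U$ on $\RR^2$ such that $U^\psi\rightharpoonup\int\psi\bar U$ for all $\psi$. It follows that
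\[
\langle DX,U^L\rangle\to2\mu\int\phi\bar U,\qquad \liminf\lambda\|U^L\|^2\ge s\mu\int\bar U^2 .
\]

Next use $a^2\ge2ab-b^2$ in each term of $\cQ(U^L)$, with $b=L^{-1}\sum_j\partial_j\psi(x(\tau)/L)\,\theta_j$. Since $\theta_j$ is orthogonal to the first term on the right of \eqref{sbp},
\begin{align*}
\cQ(U^L)&\ge2\sum_j\fq(\Xi^{\partial_j\psi},\theta_j)-\int\nabla\psi\cdot\sD\nabla\psi+o(1)\\
&=-2\int\bar U\,\nabla\cdot\sD\nabla\psi-\int\nabla\psi\cdot\sD\nabla\psi+o(1).
\end{align*}
Let $\psi\to\psi_*$ and use $\nabla\cdot\sD\nabla\psi_*=s\mu\psi_*-2\mu\phi$. We obtain
\[
\limsup J(U^L)\le s\mu\int(2\bar U\psi_*-\bar U^2)+\int\nabla\psi_*\cdot\sD\nabla\psi_*\le\sigma_s^2 .
\]

\smallskip\noindent\emph{Conclusion.} Since $J_N(U)-J_N(W)\ge\lambda\|U-W\|^2$, the two bounds and \eqref{test} give
\[
\|U-\psi_*(\cdot/L)\|=o(L).
\]
Also $D\Phi(X)=\Phi'(X)DX+O(|\tau|\,|DX|^2)$ and $\|DX\|\le C/L$. So \eqref{XY} yields
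\[
\EE[(X-Y)\Phi(X)]=\EE\Big[\Phi'(X)\sum_{\tau\text{ from }h}c_\tau|\tau|^2DX(\tau)\,\psi_*(x(\tau)/L)\Big]+o(1).
\]
By the ergodic theorem, the inner sum tends to $2\mu\int\phi\psi_*=\sigma_s^2$ in $L^1$.\qed

\subsection{Proof of Proposition \ref{prop:slow}}
By rescaling we may assume that $X$ depends only on the heights in $B_L$. We use the two samples of Section \ref{sec:rep}, with $\cF=\cF_{KL}$ for a large constant $K$. Write
\begin{equation}\label{split}
\EE[Xg]=\EE\big[\EE[X\mid\cF]\,g\big]+\EE\Cov(X,g\mid\cF).
\end{equation}

\smallskip\noindent\emph{The sets $E_L$ and $E_{KL}$ differ with high probability.} Let $\rho$ be a smooth probability density supported in $[-\frac12,\frac12]^2$, and let $\rho_K=K^{-2}\rho(\cdot/K)$. Apply Proposition \ref{prop:hom} to the test function $\rho-\rho_K$, and denote the corresponding quantities by $\tilde X,\tilde Y,\tilde\sigma_s$. Since $\sD$ is bounded above, $\tilde\sigma_s^2\ge c\log K$ for $s$ small. By the spectral theorem,
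\[
\|\tilde X-\tilde Y\|_2^2\le\EE[\tilde X(\tilde X-\tilde Y)]=\tilde\sigma_s^2+o(1).
\]
Let $I$ be an interval of length $2M$, with $M\ge1$. In \eqref{stein} choose $\Phi$ increasing, with $\Phi'=1$ on $I$ and $|\Phi|\le CM$. This gives $\PP(\tilde X\in I)\le CM/\tilde\sigma_s+o(1)$, uniformly in $I$. The two samples are asymptotically independent, so
\[
\PP\big(|\tilde X(h)-\tilde X(h')|\le M\big)\le CM(\log K)^{-1/2}+o(1).
\]
On the other hand, apply \eqref{condvar} and \eqref{mean} to $\rho$ at scale $L$, and to $\rho_K$ at scale $KL$. We obtain
\[
\big\|\tilde X(h)-\tilde X(h')-2(j_L-j_{KL})\big\|_2\le C,
\]
with $C$ independent of $K$. If $E_L=E_{KL}$ then $j_L=j_{KL}$. Therefore
\begin{equation}\label{shield}
\PP(E_L=E_{KL})\le CM(\log K)^{-1/2}+CM^{-2}+o(1).
\end{equation}

\smallskip\noindent\emph{The first term in \eqref{split}.} Let $m=\EE[X(h)\mid\cF]$ and $m'=\EE[X(h')\mid\cF]$. If $E_L\ne E_{KL}$, then $B_L$ lies in a single child of $E_{KL}$. In that case $m=m'$, by \eqref{mean} and $\int\phi=0$. In any case $|m-m'|\le4\|\phi\|_1$. Now
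\[
2\EE X^2+o(1)=\EE\big(X(h)-X(h')\big)^2=2\,\EE\Var(X\mid\cF)+\EE(m-m')^2 .
\]
Hence $2\EE m^2=\EE(m-m')^2+o(1)$. By \eqref{shield} we can fix $K$ so that $\|m\|_2\le\eps/2$ for $L$ and $N$ large.

\smallskip\noindent\emph{The second term in \eqref{split}.} Work in the Markov domain $A_{KL}$, and let $U=U_X$. Constants may now depend on $K$. By Lemma \ref{lem:poinc},
\begin{equation}\label{UI}
\cQ(U)\le C,\qquad L^{-2}\,\EE\sum_{(h,S):\,S\cap B_L\ne\emptyset}|S|\,|U(h,S)|^{3/2}\le C .
\end{equation}
Let $W=\eta\cdot((U\wedge M)\vee(-M))$, where $\eta=\eta_{2L,K'L}$. Truncation does not increase $\cQ$, and $|W|\le|U|$. So \eqref{cap} gives
\[
\cQ(W)^{1/2}\le\cQ(U)^{1/2}+CM(\log K')^{-1/2}.
\]
By \eqref{UI} and Proposition \ref{prop:facet}, $|\langle DX,U-W\rangle|\le CM^{-1/2}+o(1)$. Since
\[
\cQ(U-W)=2\langle DX,U-W\rangle+\cQ(W)-\cQ(U),
\]
we can choose $M$ and then $K'$ so that $\cQ(U-W)\le\eps^2/4$. By \eqref{HS}, and since $\cQ(U_g)\le\|g\|_2^2$,
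\[
|\EE\Cov(X,g\mid\cF)|=|\langle Dg,W\rangle+\cQ(U_g,U-W)|\le\|W\|\,\cE_N(g)^{1/2}+\tfrac\eps2\|g\|_2 .
\]
Finally, $\|W\|\le CMK'L$.\qed

\section{Mixing time: Proof of Theorem \ref{th:mix}}\label{sec:mix}

The dynamical input is the following estimate, which takes the place of Wilson's argument.

\begin{prop}\label{prop:band}
Let $\Omega$ be as in Section \ref{sec:tower}, with $\Lambda$ of diameter at most $r$. Suppose that on $\Lambda\cup\partial\Lambda$ both $h^-$ and $h^+$ are within distance $H$ of an affine function with slope in $\cK$. For $r,H\ge C$, the Glauber dynamics restricted to $\Omega$ satisfies $\tmix\le r^2(H\log r)^C$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:mix}]
We follow the scheme of \cite{CMT}. Enlarge $\cK$ so that it contains a fixed neighborhood of $u$. Put $H=(\log L)^3$, and call an event \emph{likely} if it fails with probability at most $e^{-c(\log L)^{3/2}}$. An intersection of polynomially many likely events is likely.

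\smallskip\noindent\emph{Local relaxation.} Consider the Glauber dynamics in a set $A\subset B_L$ of diameter at most $r$. Suppose that its boundary and initial conditions are within $4H$ of an affine function $\ell$ with slope in $\cK$. Compare it with two stationary chains, whose boundary conditions approximate $\ell\pm5H$. By \eqref{flat}, monotonicity and a union bound over the updates, it is likely to stay within $6H$ of $\ell$ up to time $L^3$.

On this event it coincides with the dynamics restricted to heights within $7H$ of $\ell$. This restriction is also likely to hold at equilibrium. By Proposition \ref{prop:band}, after time $r^2(\log L)^C$ the chain can be coupled to a stationary one so that they are likely to agree.

\smallskip\noindent\emph{Descent.} Let $\varrho=L\log L$ and
\[
\psi_v(x)=u\cdot x+2H+v\big(1-(x_1^2+x_2^2)/\varrho^2\big).
\]
Put $v_n=v_0-nH/2$, where $v_0=CL$ is such that every configuration lies below $\psi_{v_0}$ in $\Lambda$. We stop when $v_n$ falls below $2H$. Define $t_0=0$ and
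\[
t_{n+1}=t_n+\varrho^2(H/v_n)(\log L)^C .
\]
We show by induction that the chain is likely to stay below $\psi_{v_n}$ throughout $[t_n,L^3]$.

Assume this for $v=v_n$, and fix $x\in\Lambda$. Let $\ell+H$ be the tangent plane to $\psi_v$ at $x$. Its slope is $u+o(1)$. Let $A$ be the part of $\Lambda$ within Euclidean distance $\varrho\sqrt{H/v}$ of $x$. Then $\psi_v\le\ell+H$ everywhere, $\psi_v\le\ell$ on $\Lambda\setminus A$, and $\xi\le\psi_v-H\le\ell$ on $\partial\Lambda$.

So, from time $t_n$ on, the chain is dominated in $A$ by the dynamics whose boundary condition is the largest height function below $\ell$, started from its largest configuration below $\ell+H$. By local relaxation and \eqref{flat}, the height of the latter at $x$ is likely to stay below $\ell(x)+H/2\le\psi_{v_{n+1}}(x)$ throughout $[t_{n+1},L^3]$. This completes the induction.

Since $\sum_nH/v_n\le C\log L$, the total time is at most $L^2(\log L)^C$. At that time, using also the symmetric lower bound, the surface is likely to be within $4H$ of the plane. Local relaxation with $A=\Lambda$ proves the upper bound.

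\smallskip\noindent\emph{Lower bound.} Let $\Lambda=B_L$ and $f=\sum_x\eta(x/L)h(x)$, where $\eta\ge0$ is a non-zero smooth function supported in $(-1,1)^2$. By \eqref{flat}, it is likely that all descending paths in $\Lambda$ have length at most $CH$. Taking $W=\eta(\cdot/L)$, we get $\langle Df,W\rangle\ge cL^2/H^2$ and $\cQ(W)\le H^C$. So \eqref{HS} gives $\Var(f)\ge L^4H^{-C}$. The Glauber Dirichlet form of $f$ is at most $CL^2$. Hence the inverse spectral gap, and therefore $\tmix$, is at least $L^2H^{-C}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:band}}
Since the slope lies in $\cK$, descending paths in $\Lambda$ have length at most $CH$. The same is then true of allowed moves.

\smallskip\noindent\emph{Step 1: the tower chain.} We use the volume between two copies as a supermartingale, as in \cite{LRS,LT15}. Let $h\le h'$. Suppose that an allowed move $(h,S)$ would violate the order, and let $S^0=S\cap\{h=h'\}$. Since $h'\vee h^S$ and $h'\wedge h^S$ belong to $\Omega$, the set $S^0$ is an allowed move from $h'$ and contains the top site of $S$. The map $S\mapsto S^0$ is therefore injective, and $c_{S^0}\ge c_S$.

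Perform these two moves together at rate $c_S$. Treat the downward moves of $h'$ symmetrically, and use all remaining rates independently. This coupling preserves the order. We have used only that $c_n$ is decreasing.

By Lemma \ref{lem:drift}, $v=V(h')-V(h)$ is a supermartingale, with values in $[0,v_*]$ for some $v_*\le Cr^2H$. If $h<h'$ at a site, the same holds at every neighbor where $h$ is lower. So each of the at least $v/H$ such sites is within distance $CH$ of a local minimum of $h$ at which $h<h'$. Each of these minima is raised alone at rate $2$. Hence $v$ decreases by one at rate at least $cv/H^3$.

The function $\Psi(v)=v\log(ev_*/v)$ is increasing and concave on $[0,v_*]$, and
\[
\Psi(v-1)-\Psi(v)+\Psi'(v)\le-1/(2v).
\]
So $\Psi(v)$ has drift at most $-c/H^3$ while $v>0$. The expected coupling time, and thus the mixing time of the tower chain, is at most $Cr^2H^4$.

\smallskip\noindent\emph{Step 2: small blocks.} A move is a sequence of at most $CH$ flips, and each flip belongs to at most $CH^2$ moves. Comparing Dirichlet forms, the Glauber dynamics has inverse spectral gap at most $Cr^2H^6$. Let $R\le CH$ be at least twice the maximal length of a move. In an $R\times R$ square there are at most $2^{R^2}$ configurations with a given boundary condition. So the mixing time of the restricted Glauber dynamics in such a square is at most $CH^{10}$.

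\smallskip\noindent\emph{Step 3: censoring.} Write $\cL=\sum_B\cL_B$, where $B$ ranges over all $R\times R$ squares, and $\cL_B$ performs the allowed moves of length $n$ contained in $B$ at rate $c_n/(R(R-n+1))$. This rate is decreasing for $n\le R/2$, and the total rate of $\cL_B$ is at most $4$. By the coupling of Step 1, $P_B=I+\cL_B/8$ is a monotone reversible kernel.

Let $\pi$ be uniform on $\Omega$, and let $\pi_B$ be the kernel that resamples the heights in $B$. We use the argument of Peres and Winkler \cite{PW}. If a law $\nu$ has an increasing density with respect to $\pi$, then so do $\nu P_B$ and $\nu\pi_B$. Moreover $\nu\pi_B=\nu P_B\pi_B$ is stochastically below $\nu P_B$.

Consider the block dynamics which applies each $\pi_B$ at rate one, started from $h^+$. By induction on the updates, its law at time $t$ is stochastically below that of the tower chain at time $t/8$. Since its density is increasing, it is also closer to $\pi$ in total variation. For $t=Cr^2H^4\log r$ this distance is at most $r^{-10}$.

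Group the block updates up to time $t$ into rounds of disjoint, non-adjacent squares, keeping the order of any two squares that touch. The number of rounds needed is the length of the longest time-ordered chain of touching squares. A union bound shows that it is at most $CR^2t$, except with probability $r^{-10}$. By Step 2, each round can be simulated by running the Glauber dynamics only in its squares for a time $CH^{10}\log(rH)$, with a total error of at most $r^{-10}$.

By the censoring inequality \cite{PW}, the uncensored Glauber dynamics started from $h^+$ is at least as close to $\pi$ as this censored one. It is therefore within $3r^{-10}$ of $\pi$ at time $r^2(H\log r)^C$. The same holds from $h^-$. Summing the expected height differences over the sites, the two extremal chains have coalesced by then with probability at least $1-Cr^{-7}$.\qed

\begin{thebibliography}{99}
\bibitem{AT} A. Aggarwal, F. Toninelli, \emph{Mixing times for Glauber dynamics of lozenge tilings of the hexagon}, arXiv:2605.26664.
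\bibitem{AD} R. Ahlswede, D. E. Daykin, \emph{An inequality for the weights of two families of sets, their unions and intersections}, Z. Wahrsch. Verw. Gebiete 43 (1978).
\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).
\bibitem{CMT} P. Caputo, F. Martinelli, F. L. Toninelli, \emph{Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach}, Comm. Math. Phys. 311 (2012); arXiv:1101.4190.
\bibitem{CPST} N. Chandgotia, R. Peled, S. Sheffield, M. Tassy, \emph{Delocalization of uniform graph homomorphisms from $\ZZ^2$ to $\ZZ$}, Comm. Math. Phys. 387 (2021).
\bibitem{CEP} H. Cohn, N. Elkies, J. Propp, \emph{Local statistics for random domino tilings of the Aztec diamond}, Duke Math. J. 85 (1996).
\bibitem{DHLRR} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi, G. Ray, \emph{Logarithmic variance for the height function of square-ice}, Comm. Math. Phys. 396 (2022).
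\bibitem{DKMO} H. Duminil-Copin, A. Karrila, I. Manolescu, M. Oulamara, \emph{Delocalization of the height function of the six-vertex model}, J. Eur. Math. Soc. 26 (2024).
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, preprint (2026).
\bibitem{GG} S. Ganguly, R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180.
\bibitem{GOS} G. Giacomin, S. Olla, H. Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. 29 (2001).
\bibitem{GMT} A. Giuliani, V. Mastropietro, F. L. Toninelli, \emph{Non-integrable dimers: universal fluctuations of tilted height profiles}, Comm. Math. Phys. 377 (2020).
\bibitem{GMP} L. A. Goldberg, R. Martin, M. Paterson, \emph{Random sampling of 3-colorings in $\ZZ^2$}, Random Structures Algorithms 24 (2004).
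\bibitem{HS} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).
\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).
\bibitem{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).
\bibitem{LT15} B. Laslier, F. L. Toninelli, \emph{How quickly can we sample a uniform domino tiling of the $2L\times2L$ square via Glauber dynamics?}, Probab. Theory Related Fields 161 (2015).
\bibitem{LT23} B. Laslier, F. Toninelli, \emph{The mixing time of the lozenge tiling Glauber dynamics}, Ann. H. Lebesgue 6 (2023).
\bibitem{LRS} M. Luby, D. Randall, A. Sinclair, \emph{Markov chain algorithms for planar lattice structures}, SIAM J. Comput. 31 (2001).
\bibitem{NS} A. Naddaf, T. Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. 183 (1997).
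\bibitem{PW} Y. Peres, P. Winkler, \emph{Can extra updates delay mixing?}, Comm. Math. Phys. 323 (2013).
\bibitem{RT} D. Randall, P. Tetali, \emph{Analyzing Glauber dynamics by comparison of Markov chains}, J. Math. Phys. 41 (2000).
\bibitem{She} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).
\bibitem{Spo} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. 71 (1993).
\bibitem{Wilson} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).
\end{thebibliography}

\end{document}
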